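\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dH}{\dim_{\mathcal{H}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\spann}{span}

\begin{document}

\title[The optimal dimension of Fourier-constrained measures]{On the optimal dimension of Fourier-constrained measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{28A78, 42A55, 42B10}
\keywords{uncertainty principle, Hausdorff dimension, bundle measures, entropy, Riesz products}

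\begin{abstract}
We give a formula for the least Hausdorff dimension of a vector measure whose Fourier transform takes values in a given smooth bundle over $S^{n-1}$. The minimum is attained, and it is determined by the entropy of trigonometric polynomials obeying the same constraint. Ayoush and Wojciechowski conjectured that, for line bundles, this dimension is the integer given by the most singular flat measure. We disprove the conjecture for every $n\ge 3$: among the bundles for which it predicts $n-1$, the true values are dense in $[1,n-1]$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a question that goes back to Roginskaya and Wojciechowski \cite{RW}: how singular can a vector measure be if the direction of its Fourier transform is prescribed? The extremal measures were expected to live on linear subspaces, as they do for gradients of $BV$ functions. We show that the answer is governed by an entropy, and that it can be much smaller than the subspaces suggest. We first fix the setting.

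Let $n\geq 2$, let $E$ be a finite-dimensional Hermitian space and let $d\geq 1$. A \emph{smooth bundle} is a $C^\infty$ map $\phi\colon S^{n-1}\to\G_{\C}(d,E)$ into the Grassmannian of $d$-dimensional subspaces of $E$. We put $\phi(\xi)=\phi(\xi/|\xi|)$ for $\xi\neq0$. The \emph{level sets} of $\phi$ are
\[
\phi^{-1}(v)=\{\xi\in S^{n-1}: v\in\phi(\xi)\},\qquad v\in E\setminus\{0\}.
\]
The lower Hausdorff dimension of a non-zero measure $\mu$ is
\[
\dH(\mu)=\inf\{\dH(B): B\text{ Borel},\ |\mu|(B)>0\}.
\]

\begin{definition}
The class $\M_\phi$ of measures \emph{subordinated} to $\phi$ consists of the finite $E$-valued measures $\mu$ on $\R^n$ with $\widehat\mu(\xi)\in\phi(\xi)$ for all $\xi\ne0$. The \emph{optimal dimension} of $\phi$ is
\[
\dim(\phi)=\inf\{\dH(\mu):\mu\in\M_\phi,\ \mu\neq0\}.
\]
\end{definition}

\begin{definition}
Let $R\geq1$ and $0<\eps<1$. A trigonometric polynomial $f\colon\T^n\to E$ of degree at most $R$ is \emph{$(R,\eps)$-admissible} if
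\[
\widehat f(k)\in\phi(k)\quad\text{for }k\neq0,\qquad \|f\|_1=1,\qquad |\widehat f(0)|\geq1-\eps .
\]
We denote by $H_\phi(R,\eps)$ the maximum of $\int_{\T^n}|f|\log|f|$ over such $f$.
\end{definition}

For small $\eps$, the last two conditions say that $f$ is close to a probability density times a fixed unit vector. Note that $H_\phi(R,\eps)$ is the value of a finite-dimensional extremal problem. It increases in both variables, and $0\le H_\phi(R,\eps)\le n\log(2R+1)$. Our first theorem expresses the optimal dimension through this quantity.

\begin{thm}\label{formula}
For every smooth bundle $\phi$,
\[
\dim(\phi)=n-\lim_{\eps\to0}\ \limsup_{R\to\infty}\frac{H_\phi(R,\eps)}{\log R},
\]
and the same holds with $\liminf$ in place of $\limsup$. Moreover, there is a non-zero $\mu\in\M_\phi$ with $\dH(\mu)=\dim(\phi)$.
\end{thm}

A martingale model of the problem was solved, also in terms of entropy, by Ayoush, Stolyarov and Wojciechowski \cite{ASW}. Theorem~\ref{formula} is the Euclidean counterpart of their result.

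We now recall what was known in $\R^n$. Two estimates of $\dim(\phi)$ come from linear subspaces. The lower one uses subspaces that avoid the level sets.

\begin{thm}[Theorem 1.1 in \cite{S}]\label{stol}
Let $\phi$ be a smooth bundle. If for each $v\ne0$ some $k$-dimensional subspace of $\R^n$ is disjoint from $\phi^{-1}(v)\cap(-\phi^{-1}(v))$, then $\dim(\phi)\geq k$.
\end{thm}

The case $k=1$ originates in \cite{RW}, and the case $k=n$ follows from Uchiyama's theorem \cite{U}. For constraints given by differential operators the bound was proved in \cite{ADHR}. Ayoush \cite{A} showed that it is not always sharp. He proved that $\dim(\phi)\geq n/2$ if each level set can be moved off itself by an orthogonal map.

The upper estimate uses subspaces contained in the level sets. Suppose that $L\cap S^{n-1}\subset\phi^{-1}(v)$ for a subspace $L$ of dimension $m\ge1$. Then the flat measure $v\HH^{n-m}_{|L^\perp}$ can be localized to an element of $\M_\phi$ (see Lemma~\ref{loc}), so $\dim(\phi)\le n-m$. The two estimates together give
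\begin{equation}\label{range}
\dim(\phi)\in\{0\}\cup[1,n-1]\cup\{n\}.
\end{equation}

For a non-constant line bundle ($d=1$), let $a(\phi)$ be the largest dimension of a subspace $L$ such that $\phi$ is constant on $L\cap S^{n-1}$. Ayoush and Wojciechowski conjectured that flat measures are extremal.

\begin{con}[Conjecture 1.5 in \cite{AW}]\label{conj}
If $\phi$ is a smooth non-constant line bundle, then $\dH(\mu)\geq n-a(\phi)$ for every non-zero $\mu\in\M_\phi$.
\end{con}

They proved this for the rectifiable parts of $\mu$. By Theorem~\ref{stol}, the conjecture holds when $a(\phi)\in\{0,n-1\}$, and hence for $n=2$. Our main result is that it fails in all higher dimensions, by as much as \eqref{range} allows.

\begin{thm}\label{dense}
Let $n\geq3$ and $1\le\alpha<\beta\le n-1$. There is a smooth even line bundle $\phi$ over $S^{n-1}$ such that every level set of $\phi$ meets every great circle in a set of length zero, and
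\[
\alpha<\dim(\phi)<\beta .
\]
In particular $a(\phi)=1$, so Conjecture~\ref{conj} would give $\dim(\phi)=n-1$.
\end{thm}

Thus the optimal dimension need not be an integer, and the interval in \eqref{range} contains no further gaps. Theorem~\ref{dense} needs a lower bound that is almost sharp at fractional values. It is supplied by the following criterion, which asks that no great subsphere pass near too much of a level set.

\begin{thm}\label{crit}
For $0<\alpha<n$ there is $c=c(n,\alpha)>0$ with the following property. Let $\phi$ be a smooth bundle. Suppose that each level set of $\phi$ can be covered by finitely many balls $B(\theta_i,\delta_i)$, with $\theta_i\in S^{n-1}$ and $0<\delta_i\le\frac1{10}$, such that
\begin{equation}\label{potential}
\sup_{e\in S^{n-1}}\ \sum_i\frac{\delta_i^{\,n-1}}{(\delta_i+|\langle e,\theta_i\rangle|)^{\alpha}}\le c .
\end{equation}
Then $\dim(\phi)\geq\alpha$.
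\end{thm}

We do not know whether every number in $[1,n-1]$ is exactly equal to some $\dim(\phi)$. Also, the bundles of Theorem~\ref{dense} are built from smooth cut-off functions and not from polynomials. So they are not counterexamples to the analogue of Conjecture~\ref{conj} for differential operators stated in \cite{ADHR}. They do show that this analogue cannot follow from smoothness and homogeneity of the symbol alone.

The paper is organized as follows. Theorem~\ref{formula} is proved in Section~\ref{s:entropy} and Theorem~\ref{crit} in Section~\ref{s:crit}. In Section~\ref{s:dense} we prove Theorem~\ref{dense} by means of Riesz products over random generalized arithmetic progressions. That section also contains an explicit counterexample to Conjecture~\ref{conj} (Example~\ref{explicit}), which depends only on Lemmas~\ref{loc} and~\ref{riesz}.

\subsection{Notation}
We use $\widehat\mu(\xi)=\int e^{-2\pi i\langle x,\xi\rangle}d\mu(x)$, and the spectrum of $\mu$ is the support of $\widehat\mu$. Functions and measures on $\T^n=\R^n/\Z^n$ are identified with periodic ones on $\R^n$. The degree of a trigonometric polynomial is the largest Euclidean norm of its frequencies. The periodization of $g\in L^1(\R^n)$ is $\widetilde g=\sum_{k\in\Z^n}g(\cdot+k)$; its Fourier coefficients are $\widehat g(k)$.

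Balls $B(x,r)$ are closed. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. For a finite non-negative measure $\sigma$ we have (\cite[Proposition 10.2]{F2})
\begin{equation}\label{locdim}
\dH(\sigma)=\operatorname*{ess\,inf}_{x}\ \liminf_{r\to0}\frac{\log\sigma(B(x,r))}{\log r},
\end{equation}
where the essential infimum is taken with respect to $\sigma$.

\section{Entropy of subordinated trigonometric polynomials}\label{s:entropy}

\subsection{Localization}
As in \cite{AW,S}, we localize measures by weights with compact spectrum. Fix an even, strictly positive Schwartz function $\rho$ with spectrum in $B(0,1)$. Let $w$ be the multiple of $\rho*(1+|\cdot|)^{-n-2}$ with integral one. Then $w$ is even, has spectrum in $B(0,1)$, and satisfies $w(x)\simeq(1+|x|)^{-n-2}$ and $|\nabla w|\lesssim w$. Put $w_T(x)=T^{-n}w(x/T)$. For $T\geq1$ we have
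\begin{equation}\label{lip}
|w_T(x)-w_T(y)|\lesssim T^{-1}|x-y|\,(1+|x-y|)^{n+2}\,w_T(y).
\end{equation}

Let $\psi_0$ be a smooth radial function supported in $B(0,1)$ and equal to $1$ on $B(0,\frac12)$, and put $\psi(\xi)=\psi_0(\xi/2)-\psi_0(\xi)$. Let $P(\xi)$ be the orthogonal projection onto $\phi(\xi)^\perp$. Define matrix-valued Schwartz functions $\kappa_j=2^{jn}\kappa_0(2^j\cdot)$, $j\in\Z$, by
\[
\widehat{\kappa_j}(\xi)=\psi(2^{-j}\xi)P(\xi).
\]

\begin{definition}
An $E$-valued Radon measure $V$ is \emph{weakly subordinated} to $\phi$ if $\int w\,d|V|<\infty$ and $\kappa_j*V=0$ for all $j\in\Z$.
\end{definition}

Elements of $\M_\phi$ are weakly subordinated to $\phi$. So are periodic measures with $\widehat V(k)\in\phi(k)$ for $k\ne0$, as well as their translates and dilates.

\begin{lem}\label{loc}
Let $V$ be weakly subordinated to $\phi$ and let $T\geq1$. There is $\omega\in L^1(\R^n,E)$ with
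\[
\widehat \omega=(1-\psi_0)\,P\,\widehat{w_TV},\qquad \|\omega\|_1\le \frac{C_\phi}{T}\int w_T\,d|V| .
\]
Consequently, $\M_\phi$ contains a measure with the same singular part as $wV$.
\end{lem}

\begin{proof}
Since $\kappa_j*V=0$, we have
\[
\kappa_j*(w_TV)(x)=\int\kappa_j(x-y)\big(w_T(y)-w_T(x)\big)\,dV(y).
\]
By \eqref{lip}, for $j\geq0$ the $L^1$ norm of this function is $\lesssim2^{-j}T^{-1}\int w_T\,d|V|$. Take $\omega=\sum_{j\geq0}\kappa_j*(w_TV)$.

For the last assertion let $T=1$ and $\mu=wV-\check\psi_0*(wV)-\omega$. This measure differs from $wV$ by an integrable function, and $\widehat\mu=(1-\psi_0)(I-P)\widehat{wV}$. Hence $\mu\in\M_\phi$.
\end{proof}

\subsection{The estimate from below}
Dyadic martingales do not respect Fourier constraints. We replace them by a Markov chain whose transition densities have compact spectrum, and then average entropy over scales, in the spirit of \cite{ASW,HS}.

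\begin{lem}\label{lower}
For $0<\eps<1$ there is $C=C(\phi,\eps)$ such that for all $\lambda\geq2$,
\[
\dim(\phi)\geq n-n\eps-\frac{H_\phi(\lambda+1,\eps)+C}{\log\lambda}.
\]
\end{lem}

\begin{proof}
Let $\mu\in\M_\phi$ have total variation one. Write $\mu=p\sigma$, where $\sigma=|\mu|$ and $|p|=1$. Fix $T\geq1$ with $C_\phi/T\le\eps/4$, and abbreviate $H=H_\phi(\lambda+1,\eps)$. Constants denoted by $C$ depend only on $\phi$ and $\eps$.

\emph{Step 1: the chain.} Let $X,Z_0,Z_1,\dots$ be independent, where $X$ has law $\sigma$ and each $Z_i$ has density $w_T$. Put
\[
Y_j=X-\sum_{i\geq j}\lambda^{-i}Z_i,\qquad\text{so that}\qquad Y_{j+1}=Y_j+\lambda^{-j}Z_j .
\]
Since $\EE|Z_i|<\infty$, the series converges and $Y_j\to X$ almost surely.

The density $W$ of $\sum_{i\geq0}\lambda^{-i}Z_i$ is the convolution of $w_T$ with an even probability measure. So $W$ is even, has spectrum in $B(0,1)$, and satisfies $W\geq c\,w$ for some $c>0$. Let $W_j=\lambda^{jn}W(\lambda^j\cdot)$. Then $Y_j$ has the density $u_j=\sigma*W_j>0$. The function $U_j=\mu*W_j$ belongs to $\M_\phi$ and satisfies $|U_j|\le u_j$.

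Let $\FF_j$ be generated by $Y_0,\dots,Y_j$, or equivalently by $Y_j,Z_0,\dots,Z_{j-1}$. The variables $Z_0,\dots,Z_{j-1}$ are independent of $(X,Y_j,Z_j)$. Therefore
\[
M_j:=\EE[p(X)\mid\FF_j]=\frac{U_j(Y_j)}{u_j(Y_j)}.
\]
As $X=\lim Y_j$, martingale convergence gives $M_j\to p(X)$, so $|M_j|\to1$ almost surely. Define the random functions
\[
g_j(z)=w_T(z)\frac{u_{j+1}(Y_j+\lambda^{-j}z)}{u_j(Y_j)},\qquad
G_j(z)=w_T(z)\frac{U_{j+1}(Y_j+\lambda^{-j}z)}{u_j(Y_j)}.
\]
Since $Z_j$ is independent of $Y_{j+1}$, the function $g_j$ is the conditional density of $Z_j$ given $\FF_j$. Both $g_j$ and $G_j$ have spectrum in $B(0,\lambda+1)$. Moreover, $|G_j|\le g_j$ and $\int G_j=M_j$.

\emph{Step 2: one scale.} We claim that
\begin{equation}\label{onescale}
\int_{\R^n}g_j\log g_j\le H+n\eps\log\lambda+C\qquad\text{whenever }|M_j|\geq1-\tfrac\eps4 .
\end{equation}
Apply Lemma~\ref{loc} to $V=G_j/w_T$, and let $f$ be the periodization of $G_j-\omega$. Then $\widehat f(0)=M_j$, and $\widehat f(k)=(I-P(k))\widehat{G_j}(k)\in\phi(k)$ for $k\neq0$. Also $\|f-\widetilde G_j\|_1\le\eps/4$. Since $|\widetilde G_j|\le\widetilde g_j$ and $\|\widetilde G_j\|_1\geq|M_j|$, we obtain $\||f|-\widetilde g_j\|_1\le\eps/2$. It follows that $f_0=f/\|f\|_1$ is $(\lambda+1,\eps)$-admissible and that $\||f_0|-\widetilde g_j\|_1\le\eps$.

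Both $f_0$ and $\widetilde g_j$ have $L^1$ norm one and at most $\Lambda=(2\lambda+3)^n$ frequencies, so they are bounded by $\Lambda$. For $s,t\in[0,\Lambda]$ we have
\[
|s\log s-t\log t|\le(1+\log\Lambda)|s-t|+1 .
\]
Using $g_j\le\widetilde g_j$, we conclude that
\[
\int_{\R^n}g_j\log g_j\le\int_{\T^n}\widetilde g_j\log\widetilde g_j\le H+\eps(1+\log\Lambda)+1,
\]
which gives \eqref{onescale}.

\emph{Step 3: summation over scales.} Consider
\[
\Delta_j=\log\frac{u_{j+1}(Y_{j+1})}{u_j(Y_j)}=\log g_j(Z_j)-\log w_T(Z_j).
\]
The variables $\log w_T(Z_j)$ are independent, identically distributed and square integrable. We have $\EE[e^{-\Delta_j}\mid\FF_j]=\int w_T=1$ and $g_j\le\Lambda$. Hence the variables $\log g_j(Z_j)$ are bounded in $L^2$. Their conditional expectations with respect to $\FF_j$ are $\int g_j\log g_j$. The strong law of large numbers for martingale differences and \eqref{onescale} now give, almost surely,
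\begin{equation}\label{growth}
\limsup_{J\to\infty}\frac{\log u_J(Y_J)}{J}\le H+n\eps\log\lambda+C .
\end{equation}

On the other hand, $W\geq c\,w$ implies
\[
u_J(Y_J)\gtrsim\lambda^{Jn}\,\sigma(B(X,\lambda^{-J}))\,\big(2+\lambda^J|Y_J-X|\big)^{-n-2}
\]
uniformly in $J$. The variables $\lambda^J|Y_J-X|$ have a common law with finite mean. By the Borel--Cantelli lemma they are almost surely at most $J^2$ for large $J$. Thus \eqref{growth} yields
\[
\liminf_{J\to\infty}\frac{\log\sigma(B(X,\lambda^{-J}))}{\log\lambda^{-J}}\geq n-n\eps-\frac{H+C}{\log\lambda}
\]
almost surely, and \eqref{locdim} completes the proof.
\end{proof}

\subsection{An extremal measure}
Put
\[
h=\lim_{\eps\to0}\limsup_{R\to\infty}\frac{H_\phi(R,\eps)}{\log R}.
\]
We magnify almost extremal polynomials at a random place and scale. This device is due to Furstenberg \cite{Fu}; see also \cite{HS}. A related unpublished result of Nazarov on tangent measures is reported in \cite{S}.

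\begin{lem}\label{extremal}
There are a unit vector $v\in E$ and a non-zero Radon measure $\nu\geq0$ such that $v\nu$ is weakly subordinated to $\phi$ and $\dH(\nu)\le n-h$.
\end{lem}

\begin{proof}
Choose $\eps_i\to0$, integers $N_i\to\infty$ and $(2^{N_i},\eps_i)$-admissible $f_i$ with
\[
\int_{\T^n}|f_i|\log|f_i|\geq(h-o(1))N_i\log2 .
\]
We may assume that $v_i=\widehat f_i(0)/|\widehat f_i(0)|$ converges to some $v$. The identity
\[
\big|f_i-v_i|f_i|\big|^2=2|f_i|\big(|f_i|-\operatorname{Re}\langle f_i,v_i\rangle\big)
\]
and the Cauchy--Schwarz inequality give $\|f_i-v_i|f_i|\|_1\le\sqrt{2\eps_i}$. So there are positive numbers $\tau_i\to0$ with $\|f_i-v|f_i|\|_1\le\tau_i$.

\emph{Step 1: dyadic entropy.} For a probability measure $\eta$ on $[0,1]^n$ let $S_m(\eta)=-\sum_Q\eta(Q)\log\eta(Q)$, where $Q$ runs over the half-open dyadic cubes of side $2^{-m}$. Let $\sigma_i$ be the restriction of $|f_i|\,dx$ to $[0,1)^n$.

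The polynomial $f_i$ is reproduced by convolution with a fixed Schwartz kernel dilated to the scale $2^{-N_i}$. Hence $\sup_Q|f_i|\lesssim|f_i|*w_{2^{-N_i}}$ on each cube $Q$ of that side, and $\sum_{Q\subset[0,1)^n}|Q|\sup_Q|f_i|\lesssim1$. By Jensen's inequality,
\begin{align*}
\int_{\T^n}|f_i|\log|f_i|&\le\sum_Q\sigma_i(Q)\log\frac{|Q|\sup_Q|f_i|}{\sigma_i(Q)}+\sum_Q\sigma_i(Q)\log\frac{\sigma_i(Q)}{|Q|}\\
&\le C+nN_i\log2-S_{N_i}(\sigma_i).
\end{align*}
Thus $S_{N_i}(\sigma_i)\le(n-h+o(1))N_i\log2$.

\emph{Step 2: random magnification.} Choose $j$ uniformly in $\{0,\dots,N_i-1\}$. Then choose a dyadic cube $Q\subset[0,1)^n$ of side $2^{-j}$ with probability $\sigma_i(Q)$. Let $V_i$ be the image of the periodic measure $\sigma_i(Q)^{-1}f_i\,dx$ under the homothety that maps $Q$ onto $[0,1)^n$. It is weakly subordinated to $\phi$. Put $\nu_i=|V_i|$, and let $\eta_i$ be the restriction of $\nu_i$ to $[0,1)^n$, which is a probability measure.

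The periodization of $w$ is bounded. Summing over $Q$, we therefore get
\begin{equation}\label{moments}
\EE\int w\,d\nu_i\lesssim1,\qquad \EE\int w\,d|V_i-v\nu_i|\lesssim\tau_i .
\end{equation}
Since $\kappa_l*V_i=0$, the second bound gives, for fixed $l\in\Z$ and $x\in\R^n$,
\begin{equation}\label{defect}
\EE\,|\kappa_l*(v\nu_i)(x)|\le C_{l,x}\,\tau_i .
\end{equation}
For fixed $m$, the chain rule for entropy and Step 1 give
\begin{equation}\label{chain}
\begin{split}
\EE\,S_m(\eta_i)&=\frac1{N_i}\sum_{j<N_i}\big(S_{j+m}(\sigma_i)-S_j(\sigma_i)\big)\\
&\le\frac m{N_i}\big(S_{N_i}(\sigma_i)+mn\log 2\big)\le(n-h+o(1))\,m\log2 .
\end{split}
\end{equation}

\emph{Step 3: the limit.} The sets $\{\nu\geq0:\int w\,d\nu\le A\}$ are compact in the vague topology, so by \eqref{moments} the laws of $(\nu_i,\eta_i)$ are tight. By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and assume that almost surely $\nu_i\to\nu$ vaguely and $\eta_i\to\eta$ weakly. Here $\eta$ is a probability measure on $[0,1]^n$ and $\eta\le\nu$.

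Fix $l$ and $x$. By \eqref{moments}, \eqref{defect} and Fatou's lemma, almost surely
\[
\int w\,d\nu_i+\tau_i^{-1}|\kappa_l*(v\nu_i)(x)|
\]
is bounded along some subsequence. Since $|\kappa_l|=o(w)$ at infinity, it follows that $\int w\,d\nu<\infty$ and $\kappa_l*(v\nu)(x)=0$. Using all $l$, all rational $x$ and continuity in $x$, we see that $v\nu$ is almost surely weakly subordinated to $\phi$.

Weak convergence of $\eta_i$ to $\eta$ implies
\[
S_m(\eta)\le\liminf_iS_m(\eta_i)+n\log3 .
\]
Indeed, one can couple points with laws $\eta_i$ and $\eta$ so that they lie in equal or adjacent cubes with probability tending to one. Now \eqref{chain} and two applications of Fatou's lemma give
\[
\EE\ \liminf_{m\to\infty}\frac{S_m(\eta)}{m\log2}\le n-h .
\]
Fix a realization for which this lower limit is at most $n-h$ and $v\nu$ is weakly subordinated to $\phi$. We have
\[
S_m(\eta)\geq-\int\log\eta\big(B(x,\sqrt n\,2^{-m})\big)\,d\eta(x).
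\]
Fatou's lemma and \eqref{locdim} show that $\dH(\nu)\le\dH(\eta)\le n-h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
Let $\lambda\to\infty$ and then $\eps\to0$ in Lemma~\ref{lower}. This gives
\[
n-\dim(\phi)\le\lim_{\eps\to0}\liminf_{R\to\infty}\frac{H_\phi(R,\eps)}{\log R}\le h .
\]
If $h=0$, every non-zero element of $\M_\phi$ has dimension $n$, and we are done. Suppose that $h>0$, and take $v\nu$ from Lemma~\ref{extremal}. Lemma~\ref{loc} provides $\mu\in\M_\phi$ with the same singular part as $wv\nu$. Since $w>0$ and sets of dimension less than $n$ are Lebesgue null, $\dH(\mu)\le n-h$. Hence both inequalities above are equalities, and $\mu$ is extremal.
\end{proof}

\section{Proof of Theorem~\ref{crit}}\label{s:crit}

We will bound the Riesz potential of the extremal measure. Condition \eqref{potential} makes the relevant part of the Riesz kernel pointwise smaller than half of the whole kernel. By positivity, that part can be absorbed.

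\begin{proof}[Proof of Theorem~\ref{crit}]
Take $v$ and $\nu$ from Lemma~\ref{extremal}. By Theorem~\ref{formula}, it suffices to show that $\dH(\nu)\geq\alpha$. Let $F=\phi^{-1}(v)$ and
\[
\Gamma=\{t\theta:t>0,\ \theta\in F\}\cup\{0\}.
\]
Outside $\Gamma$ we have $P(\xi)v\neq0$ and $P(\xi)v\,\widehat\nu=0$, so the spectrum of $\nu$ lies in $\Gamma$. The finite measure $\sigma=\rho\nu$ has the same null sets as $\nu$, and its spectrum lies in $\Gamma+B(0,1)$.

\emph{Step 1: a partition of unity} (cf. \cite{HP}). Take the cover of $F$ given by the assumption. By the Vitali lemma, after discarding some of the balls we may assume that they are disjoint and that the balls $B(\theta_i,3\delta_i)$ cover $F$. This preserves \eqref{potential}. Order them so that $\delta_1\geq\delta_2\geq\cdots$.

Let $\zeta\colon\R^n\to[0,1]$ be smooth, supported in $B(0,5)$ and equal to $1$ on $B(0,4)$. Put
\[
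\zeta_i=\zeta\Big(\frac{\cdot-\theta_i}{\delta_i}\Big),\qquad \chi_i=\zeta_i\prod_{l<i}(1-\zeta_l).
\]
Then $\chi=\sum_i\chi_i$ equals $1$ in a neighbourhood of $F$. By disjointness, a given point lies in the supports of boundedly many $\zeta_l$ with $\delta_l$ in a given dyadic range. So the sum of $\delta_l^{-1}$, over those $l\le i$ for which the support of $\zeta_l$ contains the point, is $\lesssim\delta_i^{-1}$. The Leibniz rule now gives $|\nabla^m\chi_i|\le C_{m,n}\,\delta_i^{-m}$ for all $m$.

\emph{Step 2: the kernels.} Let $c_\alpha|\xi|^{\alpha-n}$ be the Fourier transform of $I(x)=|x|^{-\alpha}$. For $j\in\Z$ define $K_{i,j}$ by
\[
\widehat{K_{i,j}}(\xi)=c_\alpha|\xi|^{\alpha-n}\,\psi(2^{-j}\xi)\,\chi_i(\xi/|\xi|).
\]
Substitute $\xi=2^j(t\theta_i+\delta_iy)$ with $y\perp\theta_i$. On the support we have $t\simeq1$ and $|y|\lesssim1$. There the derivatives of $(\xi/|\xi|-\theta_i)/\delta_i$ with respect to $(t,y)$ are bounded uniformly in $i$ and $j$. Hence the same is true of $2^{j(n-\alpha)}\widehat{K_{i,j}}$, and integration by parts gives
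\[
|K_{i,j}(x)|\lesssim2^{j\alpha}\delta_i^{\,n-1}\big(1+2^j(\delta_i|x|+|\langle x,\theta_i\rangle|)\big)^{-n}.
\]
The constant depends only on $n$ and $\alpha$. Summing over $j$ and then over $i$, we get
\begin{equation}\label{half}
\sum_{i,j}|K_{i,j}(x)|\le C_{n,\alpha}\sum_i\frac{\delta_i^{\,n-1}}{(\delta_i|x|+|\langle x,\theta_i\rangle|)^\alpha}\le\frac12I(x),
\end{equation}
provided that $c=1/(2C_{n,\alpha})$ in \eqref{potential}.

\emph{Step 3: absorption.} Let $\sigma_t\geq0$ be the convolution of $\sigma$ with the heat kernel at time $t$. It is a Schwartz function, so $I*\sigma_t$ is finite everywhere and
\begin{align*}
I*\sigma_t(x)={}&c_\alpha\int\big(1-\chi(\xi/|\xi|)\big)|\xi|^{\alpha-n}\,\widehat{\sigma_t}(\xi)\,e^{2\pi i\langle x,\xi\rangle}d\xi\\
&+\sum_{i,j}K_{i,j}*\sigma_t(x).
\end{align*}
The support of $1-\chi(\xi/|\xi|)$ meets $\Gamma+B(0,1)$ in a bounded set. So the first term is bounded by a constant $A$ independent of $t$ and $x$. By \eqref{half}, the second term is at most $\frac12I*\sigma_t(x)$ in modulus. Hence $I*\sigma_t\le2A$, and $\sigma_t$ gives mass at most $2Ar^\alpha$ to every ball of radius $r$. Letting $t\to0$, we obtain $\sigma(B(x,r))\lesssim r^\alpha$. Thus $\dH(\nu)=\dH(\sigma)\geq\alpha$.
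\end{proof}

\section{Proof of Theorem~\ref{dense}}\label{s:dense}

We first reduce the problem to the construction of a single level set. Let $F\subset S^{n-1}$ be closed and symmetric. Choose a smooth even function $\gamma\geq0$ on $S^{n-1}$ whose zero set is exactly $F$, and define
\[
\phi_F(\xi)=\spann\big\{\big(1,\ \gamma(\xi)\,\xi\otimes\xi\big)\big\}\subset E:=\C\oplus\C^{n\times n},\qquad\xi\in S^{n-1}.
\]
This is a smooth even line bundle, and it is the complexification of a real one, as in \cite{AW}. The level set of $v_0=(1,0)$ is $F$. Every other non-empty level set is a pair of antipodal points. We therefore look for a set $F$ such that:
\begin{enumerate}[(A)]
\item the cone over $F$ contains the spectrum of a positive periodic measure of dimension less than $\beta$;
\item $F$ has a cover satisfying \eqref{potential};
\item $F$ meets every great circle in a set of length zero.
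\end{enumerate}

For an integer $N\geq2$ and vectors $b_1,\dots,b_\ell\in\Z^n$, write
\[
a(k)=\sum_{i=1}^\ell k_ib_i,\qquad A=\big\{a(k):k\in\{-N,\dots,N\}^\ell,\ k\neq0\big\},
\]
and $A_0=A\cup\{0\}$. Assume that $0\notin A$, and let $\lambda\geq1+2\max_{a\in A}|a|$ be an integer. Then
\begin{equation}\label{tail}
\Big|\sum_{j\geq1}\lambda^{-j}a_j\Big|\le\frac12\qquad\text{for all }a_j\in A_0 .
\end{equation}
Our set will be
\begin{equation}\label{F}
F=\Big\{\frac{\xi}{|\xi|}:\xi\in K\Big\},\qquad K=\Big\{\sum_{j\geq0}\lambda^{-j}a_j:\ a_j\in A_0,\ a_0\neq0\Big\}.
\end{equation}
It is compact and symmetric. By \eqref{tail}, $0\notin K$ and
\begin{equation}\label{cover}
F\subset\bigcup_{a\in A}B\Big(\frac a{|a|},\frac1{|a|}\Big).
\end{equation}

The measure in (A) is a generalized Riesz product. For dimensions of classical Riesz products see \cite{P}.

\begin{lem}\label{riesz}
There is an absolute constant $C_0$ such that the set \eqref{F} satisfies
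\[
\dim(\phi_F)\le n-\frac{\ell\log(N/C_0)}{\log\lambda}.
\]
\end{lem}

\begin{proof}
We use two non-negative trigonometric polynomials $p,q$ on $\T$, of degree at most $N-1$ and of mean one, such that
\[
\int_\T N^2\sin^2(\pi t)\,p(t)\,dt\le C_1,\qquad q(t)\geq c_1N\exp\big(-N^2\sin^2(\pi t)\big).
\]
Here $C_1,c_1>0$ are absolute constants. For $p$ we take a Jackson kernel. For $q$ we take the average of the Fej\'er kernel $\sin^2(\pi Nt)/(N\sin^2(\pi t))$ and its translate by $1/(2N)$. The two numerators add up to one, so $q(t)\geq\frac N2(N|\sin\pi t|+2)^{-2}$, which suffices.

Put $t_{i,j}(x)=\lambda^j\langle b_i,x\rangle$ for $1\le i\le\ell$ and $j\geq0$. A sum $\sum_{j\le J}\lambda^ja_j$ with $a_j\in A_0$ and $a_J\neq0$ belongs to $\lambda^JK$, and in particular it is not zero. Hence for any finite family of trigonometric polynomials $p_{i,j}$ of degree at most $N$,
\begin{equation}\label{product}
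\int_{\T^n}\prod_{i,j}p_{i,j}(t_{i,j}(x))\,dx=\prod_{i,j}\int_\T p_{i,j}.
\end{equation}
Let $\nu$ be a weak limit point, as $M\to\infty$, of the probability measures
\[
\prod_{j<M}\prod_{i\le\ell}p(t_{i,j}(x))\,dx
\]
on $\T^n$. All non-zero frequencies of $\nu$ have directions in $F$. So $v_0\nu$ is weakly subordinated to $\phi_F$.

Define
\[
\Sigma_M(x)=\sum_{j<M}\sum_{i\le\ell}N^2\sin^2(\pi t_{i,j}(x)),\qquad \Omega_M=\{\Sigma_M\le2C_1\ell M\}\subset\T^n .
\]
By \eqref{product}, $\int\Sigma_M\,d\nu\le C_1\ell M$. Hence $\nu(\Omega_M)\geq\frac12$ for every $M$, and the set $\Omega=\limsup_M\Omega_M$ has $\nu(\Omega)\geq\frac12$.

Since $N|b_i|\le\lambda$, the functions $Nt_{i,j}$ with $j<M$ are $\lambda^M$-Lipschitz. So $\Sigma_M\le C_2\ell M$ on the $\lambda^{-M}$-neighbourhood of $\Omega_M$, where $C_2=4C_1+2\pi^2$. On this neighbourhood
\[
\prod_{j<M}\prod_{i\le\ell}q(t_{i,j}(x))\geq(N/C_0)^{\ell M},\qquad C_0=e^{C_2}/c_1 .
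\]
By \eqref{product}, the left-hand side has integral one. Thus the neighbourhood has volume at most $(C_0/N)^{\ell M}$, and $\Omega_M$ can be covered by $\lesssim\lambda^{nM}(C_0/N)^{\ell M}$ balls of radius $\lambda^{-M}$. Summing over large $M$ gives
\[
\dH(\Omega)\le n-\frac{\ell\log(N/C_0)}{\log\lambda}.
\]
We may assume $N>C_0$, since otherwise the lemma is trivial. Then $\Omega$ is Lebesgue null, and Lemma~\ref{loc} provides an element of $\M_{\phi_F}$ that charges it.
\end{proof}

The simplest choice of generators already disproves Conjecture~\ref{conj}. It is a relative of Falconer's lattice example for distance sets \cite{F1}.

\begin{example}\label{explicit}
Let $\ell=n$, $b_i=2nNe_i$ and $\lambda=5n^2N^2$, where $e_1,\dots,e_n$ is the standard basis. Suppose that two non-zero vectors $k,k'\in\{-N,\dots,N\}^n$ have different directions. Either they point in opposite directions or $|k\wedge k'|\geq1$. In both cases
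\[
\Big|\frac k{|k|}-\frac{k'}{|k'|}\Big|\geq\frac1{|k||k'|}>\frac{|k|+|k'|}{2nN|k||k'|}=\frac1{|a(k)|}+\frac1{|a(k')|}.
\]
So any two balls in \eqref{cover} are concentric or disjoint. Their radii are less than one and a great circle is connected, so $F$ contains no great circle. Hence $a(\phi_F)=1$. On the other hand, Lemma~\ref{riesz} gives
\[
\dim(\phi_F)\le\frac n2+O\Big(\frac1{\log N}\Big),
\]
which is less than $n-1$ when $n\geq3$ and $N$ is large.
\end{example}

To reach the whole interval $[1,n-1]$ we use many random generators. The next lemma says that $A$ is then spread out almost as evenly as a random set of $R^s$ points in a cube of side $R$.

\begin{lem}\label{random}
Let $1<s<n-1$ and $0<\eta<1$. There is $\ell$ such that for every large integer $R$, with $N=\lfloor R^{s/\ell}\rfloor$, one can find $b_1,\dots,b_\ell\in\Z^n$ with the following properties.
\begin{enumerate}[(i)]
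\item $R^{1/n}\le|a|\le R^{1+\eta}$ for all $a\in A$.
\item For every rectangular box $\Pi\subset\R^n$, in any position and with all sides at least $1$,
\[
\#(A_0\cap\Pi)\le C_n\big(R^\eta+R^{s-n+2\eta}|\Pi|\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Half-spaces cut out at most $(L+1)^{n+1}$ subsets from a set of $L$ points in $\R^n$, by the Sauer--Shelah lemma. A box is an intersection of $2n$ half-spaces. So the number of distinct sets $\Pi\cap\Z^n\cap B(0,R^2)$ is polynomial in $R$.

Split each of these sets into the least possible number of pieces of cardinality at most $R^{n-s-\eta}$. Since $\#(\Pi\cap\Z^n)\lesssim|\Pi|$, a box $\Pi$ gives $\lesssim1+R^{s-n+\eta}|\Pi|$ pieces. Altogether there are at most $R^{D}$ pieces, where $D$ depends only on $n$. Fix integers $m>D/\eta$ and $\ell>2ms/\eta$. Then $N^m\le R^{\eta/2}$ and $(2N+1)^\ell\le3^\ell R^s$.

Let $b_1,\dots,b_\ell$ be independent and uniform in $\{1,\dots,R\}^n$. If the vectors $k^1,\dots,k^r\in\Z^\ell$ are linearly independent and $y_1,\dots,y_r\in\Z^n$, then
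\begin{equation}\label{indep}
\mathbb P\big(a(k^1)=y_1,\dots,a(k^r)=y_r\big)\le R^{-nr}.
\end{equation}
Indeed, choose an invertible $r\times r$ submatrix of the matrix with rows $k^1,\dots,k^r$. Once the other $\ell-r$ generators are fixed, the equations determine the remaining $r$.

The upper bound in (i) always holds for large $R$, because $|a(k)|\le\ell\sqrt n\,NR$. By \eqref{indep} with $r=1$, the lower bound fails with probability $O(R^{s+1-n})=o(1)$.

Call a piece \emph{bad} if it contains $a(k^1),\dots,a(k^m)$ for some linearly independent $k^1,\dots,k^m\in\{-N,\dots,N\}^\ell$. By \eqref{indep}, the probability that a bad piece exists is at most
\[
R^D\big(3^\ell R^s\cdot R^{n-s-\eta}\cdot R^{-n}\big)^m=3^{\ell m}R^{D-m\eta}=o(1).
\]
Fix generators for which (i) holds and no piece is bad.

For each piece, the vectors $k\in\{-N,\dots,N\}^\ell$ with $a(k)$ in that piece span a subspace of dimension less than $m$. Such a subspace projects injectively onto a coordinate subspace of the same dimension. Hence there are at most $(2N+1)^m\le R^\eta$ of these vectors. Since $A_0\subset B(0,R^2)$, summing over the pieces of $\Pi$ gives (ii).
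\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
After shrinking the interval, we may assume that $1<\alpha<\beta<n-1$, and it is enough to obtain $\alpha\le\dim(\phi)\le\beta$. Fix $s$ with $\alpha<n-s<\beta$, so that $1<s<n-1$. Choose $\eta\in(0,1)$ so small that
\begin{equation}\label{eta}
\begin{gathered}
n-\frac s{1+\eta}<\beta,\qquad n\eta<n-1-\alpha,\\
(2+\alpha)\eta<n-s-\alpha,\qquad 4\eta<n-1-s .
\end{gathered}
\end{equation}
For large $R$, take the generators from Lemma~\ref{random} and put $\lambda=\lceil2R^{1+\eta}\rceil+1$. Define $F$ by \eqref{F} and let $\phi=\phi_F$. Implicit constants below do not depend on $R$.

\emph{Property} (A). As $R\to\infty$, we have $\ell\log(N/C_0)/\log\lambda\to s/(1+\eta)$. By Lemma~\ref{riesz} and \eqref{eta}, $\dim(\phi)<\beta$ for large $R$.

\emph{Property} (B). The radii in the cover \eqref{cover} are at most $R^{-1/n}$. For this cover, the sum in \eqref{potential} equals
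\begin{equation}\label{sum}
\sum_{a\in A}|a|^{\alpha+1-n}\big(1+|\langle e,a\rangle|\big)^{-\alpha}.
\end{equation}
Group the terms according to the dyadic numbers $r,t$ for which
\[
r\le|a|<2r,\qquad t\le1+|\langle e,a\rangle|<2t .
\]
There are $O(\log^2R)$ non-empty groups, and in each of them $R^{1/n}\lesssim r\le R^{1+\eta}$ and $t\geq1$. A group lies in a box of volume $\lesssim r^{n-1}t$. By Lemma~\ref{random}(ii) and the inequalities $1<\alpha<n-1$, its contribution is
\begin{align*}
&\lesssim r^{\alpha+1-n}t^{-\alpha}\big(R^\eta+R^{s-n+2\eta}r^{n-1}t\big)\\
&\lesssim R^{\eta-(n-1-\alpha)/n}+R^{(2+\alpha)\eta-(n-s-\alpha)}.
\end{align*}
Both exponents are negative by \eqref{eta}. So \eqref{sum} tends to zero as $R\to\infty$, uniformly in $e$, and \eqref{potential} holds for large $R$.

The other level sets of $\phi$ have at most two points. Since $\alpha<n-1$, sufficiently small balls around these points also satisfy \eqref{potential}. Theorem~\ref{crit} gives $\dim(\phi)\geq\alpha$.

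\emph{Property} (C). The points of $A_0$ within distance $\frac12$ of a given affine $2$-plane lie in a box of volume $\lesssim R^{2+2\eta}$ with sides at least $1$. By Lemma~\ref{random}(ii), their number is $\lesssim R^\eta+R^{s-n+2+4\eta}$. By \eqref{eta}, this number is at most $R$ when $R$ is large.

Let $L$ be a two-dimensional subspace, and suppose that $\sum_{j\geq0}\lambda^{-j}a_j\in K\cap L$. By \eqref{tail}, each digit $a_M$ lies within distance $\frac12$ of the affine plane
\[
L-\sum_{j<M}\lambda^{M-j}a_j .
\]
So, given the preceding digits, there are at most $R$ choices of $a_M$. Thus for every $M$ the set $K\cap L$ is covered by $R^{M+1}$ balls of radius $\lambda^{-M}$. Since $R<\lambda$, we get $\HH^1(K\cap L)=0$. The radial projection is Lipschitz on $K$, so $\HH^1(F\cap L)=0$. All other level sets are finite, and the proof is complete.
\end{proof}

\end{document}
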